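\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,array}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bg}{\bar\gamma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Entire minimal graphs with prescribed blow-down]{Entire minimal graphs asymptotic to prescribed area-minimizing cylinders}
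\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every singular area-minimizing hypercone $\bC\subset\R^8$ there is an entire solution of the minimal surface equation on $\R^8$ whose graph has $\bC\times\R$ as its unique tangent cone at infinity. Together with De Giorgi's splitting theorem, this characterizes the blow-downs of entire minimal graphs in the first dimension where Bernstein's theorem fails. The cone is not assumed to be symmetric, strictly stable or strictly minimizing. In $\R^n$ the construction applies to every regular minimizing cone whose Hardt--Simon leaves decay with exponents less than $(n-1)/2$, and it gives the order of growth of the solution on each side of the cone. The main step is to find the boundary condition which a leaf with fast decay imposes on Jacobi fields along the axis of the cylinder.
\end{abstract}

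\maketitle
\tableofcontents

\section{Introduction}

An entire minimal graph in $\R^{n+1}$ is the graph $t=u(x)$ of a smooth function $u:\R^n\to\R$ which solves
\begin{equation}\label{eq-mse}
\Div\Big(\frac{Du}{\sqrt{1+|Du|^2}}\Big)=0 .
\end{equation}
The epigraph of such a function minimizes perimeter, and so it looks like a cone at large scales. The main result of this paper determines which cones occur when $n=8$.

By the work of Bernstein, Fleming, De Giorgi, Almgren and Simons, every entire solution is affine if $n\le7$; see \cite{Giusti,Mooney} for accounts. Throughout, a \emph{minimizing cone} is a cone which bounds a set of least perimeter. It is \emph{singular} if it is not a hyperplane, and \emph{regular} if it is smooth away from the origin. By Simons' theorem \cite{Simons} and dimension reduction, all minimizing cones in $\R^8$ are regular.

\begin{definition}[Blow-down]
Let $u_R(x):=R^{-1}u(Rx)$. A cone in $\R^{n+1}$ is a blow-down of $u$ if it bounds the $L^1_{\rm loc}$ limit of the epigraphs of $u_{R_i}$ for some sequence $R_i\to\infty$.
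\end{definition}

Every blow-down of a non-affine entire solution is a vertical cylinder $\bC\times\R$ over a singular minimizing cone $\bC\subset\R^n$. This goes back to De Giorgi \cite{DeGiorgi}; see also \cite[Section 4]{Simon89}. The converse problem asks whether every such cylinder is a blow-down. Bombieri--De Giorgi--Giusti \cite{BDG} solved it for the Simons cones. Their solution is odd under a reflection which exchanges the two sides of the cone, so barriers are needed on one side only. Simon \cite[Theorem 6]{Simon89} dispensed with the reflection, and constructed solutions for strictly minimizing isoparametric cones.

More recently, Mooney--Yang \cite{MY} and Qian--S.~Wang--Wei \cite{QWW} carried out these two constructions for anisotropic integrands and Lawson cones, and Y.~Wang \cite{Wang} proved the uniqueness of the Bombieri--De Giorgi--Giusti graph. Regular minimizing cones which are not isoparametric have also been found \cite{Cui,Zhang}. To our knowledge, however, the converse problem has not been settled in any dimension $n\ge 8$. The minimizing cones in $\R^8$ have not been classified, and it is not known whether they are all strictly minimizing. Hence a solution has to do without both symmetry and strictness.

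\begin{theorem}[Blow-downs in dimension eight]\label{thm-eight}
A cone in $\R^9$ is a blow-down of a non-affine entire solution of \eqref{eq-mse} on $\R^8$ if and only if it is of the form $\bC\times\R$, where $\bC\subset\R^8$ is a singular minimizing cone. The solution can be chosen to have no other blow-down.
\end{theorem}

We deduce this from a result in all dimensions. By Hardt--Simon \cite{HS}, each side of a regular singular minimizing cone $\bC$ is foliated by the dilations of a smooth minimizing hypersurface $S_\pm$. The leaf $S_\pm$ approaches $\bC$ like $|x|^{-\gamma_\pm}$, possibly with a logarithmic factor. Each exponent takes one of two values: the slow value $\gamma_1\le\frac{n-3}{2}$, or the fast value $n-3-\gamma_1$.

\begin{theorem}[Existence]\label{thm-intro}
Let $\bC\subset\R^n$ be a regular singular minimizing cone with $\gamma_+,\gamma_-<\frac{n-1}2$. There is an entire solution $u$ of \eqref{eq-mse} whose only blow-down is $\bC\times\R$, and which satisfies
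\begin{equation}\label{eq-growth}
\sup_{B_R}(\pm u)=R^{\ell_\pm+o(1)}\quad\text{as }R\to\infty,\qquad
\ell_\pm:=\frac{2(1+\gamma_\pm)}{2+\gamma_\pm-\gamma_\mp}.
\end{equation}
\end{theorem}

\begin{table}[ht]
\centering{\renewcommand{\arraystretch}{2}
\begin{tabular}{|c|c|c|c|}
\hline
$S_+$ & $S_-$ & $\ell_+$ & $\ell_-$\\ \hline\hline
slow & slow & $1+\gamma_1$ & $1+\gamma_1$\\ \hline
fast & slow & $\frac{2(1+\gamma_1+b)}{2+b}$ & $\frac{2(1+\gamma_1)}{2-b}$\\ \hline
fast & fast & $1+\gamma_1+b$ & $1+\gamma_1+b$\\ \hline
\end{tabular}}
\vspace{.3cm}
\caption{orders of growth, where $b=n-3-2\gamma_1$}
\end{table}

\begin{remark}[Scope]
\begin{enumerate}[(a)]
\item The hypothesis on $\gamma_\pm$ holds for all cones when $n=8$, and for all regular strictly minimizing cones in every dimension. See Remark \ref{rem-hyp}.
\item For $n\ge9$ we do not treat cones with non-isolated singularities, or cones with a leaf of exponent at least $\frac{n-1}2$.
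\item It is an open question whether a singular minimizing hypercone can fail to be strictly minimizing; see \cite{FTW}, where the capillary analogue is discussed. We do not answer it. Theorem \ref{thm-eight} holds whatever the answer is.
\end{enumerate}
\end{remark}

A minimal hypersurface close to $\bC\times\R$ is approximated by a Jacobi field. If both leaves are slow, the Jacobi field which generates an entire graph is $t|x|^{-\gamma_1}\varphi_1$, where $\varphi_1$ is the first eigenfunction on the link. If a leaf is fast, more singular Jacobi fields appear, and the Jacobi equation needs a boundary condition on the axis $\{0\}\times\R$. We show that the condition is dictated by $S_+$ above the point where the graph crosses the axis, and by $S_-$ below it. With $s=|(x,t)|$, the generating field then becomes
\begin{equation}\label{eq-ansatz}
(s-t)^{-\gamma_+/2}(s+t)^{-\gamma_-/2}\,sP_1(t/s)\,\varphi_1 ,
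\end{equation}
where $P_1$ is a Jacobi polynomial of degree one. When exactly one leaf is fast, this is a power of $|x|$ times the profile at a regular free boundary point of the fractional obstacle problem \cite{CSS}.

The boundary condition is derived in Section \ref{sec-limit} from barriers constructed in Section \ref{sec-barrier}. We follow Sz\'ekelyhidi \cite{Sz1,Sz2} and Edelen--Sz\'ekelyhidi \cite{ES} in measuring the distance to the cylinder by Hardt--Simon leaves, and in building barriers from leaves whose size depends on $t$. Their barriers are designed for strictly minimizing, strictly stable cones. Ours are level sets of a function whose Laplacian can be computed in the same way for slow, fast and logarithmic leaves. The passage from barriers to a boundary condition is a viscosity argument in the spirit of De Silva \cite{DeSilva}.

As in \cite{Simon89}, the entire solution is a limit of rescaled solutions of Dirichlet problems. Without symmetry, there may be finitely many $t$-independent Jacobi fields which dominate \eqref{eq-ansatz} at small scales. They could make the limit a vertical cylinder, or a graph over a proper subset of $\R^n$. We estimate their coefficients in Section \ref{sec-coeff}. In Section \ref{sec-proof} we suppress them by a topological choice of the boundary values, following the principle of Wa\.zewski \cite{Waz}, which was used near the Simons cone by Vel\'azquez \cite{Vel}.

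\section{Preliminaries and main result}\label{sec-prelim}

We fix a regular singular minimizing cone $\bC\subset\R^n$ of dimension $m=n-1$. Its link $\Sigma$ is connected, and $\R^n\setminus\bC$ has two components $E_\pm$. Let $\nu$ be the unit normal of $\bC$ pointing into $E_+$. For $(x,t)\in\R^n\times\R$ we write $r=|x|$ and $s=|(x,t)|$, and we put $Q_R=B_R\times(-R,R)$. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Jacobi fields}
In a conical neighborhood of $\bC\setminus\{0\}$ we use the coordinates $(y,z)\in\bC\times\R$ given by
\[
x=y\cos(z/|y|)+|y|\,\nu(y)\sin(z/|y|),
\]
so that $|x|=|y|$. A graph over $\bC\times\R$ means a set $\{z=w(y,t)\}$. The linearization of the minimal surface equation for such graphs is $\cL w=0$, where $\cL=\Delta_\bC+|A_\bC|^2+\p_t^2$.

Let $\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $-\Delta_\Sigma-|A_\Sigma|^2$, with orthonormal eigenfunctions $\varphi_j$ and $\varphi_1>0$. We extend each $\varphi_j$ to a smooth $0$-homogeneous function on $\R^n\setminus\{0\}$. Set
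\[
\gamma_j:=\tfrac{m-2}{2}-\sqrt{\big(\tfrac{m-2}{2}\big)^2+\lambda_j}.
\]
These numbers are real by stability, and $r^{-\gamma}\varphi_j$ is a Jacobi field exactly when $\gamma\in\{\gamma_j,m-2-\gamma_j\}$. For either value of $\gamma$,
\begin{equation}\label{eq-Lbeta}
\cL\big(V(r,t)\,r^{-\gamma}\varphi_j\big)=(L_{m-1-2\gamma}V)\,r^{-\gamma}\varphi_j,\qquad
L_\beta:=\p_r^2+\frac\beta r\p_r+\p_t^2 .
\end{equation}
A solution of $L_\beta V=0$ is called \emph{regular} at a point of the axis if it is a real-analytic function of $(r^2,t)$ near that point. The facts we need about $L_\beta$ are collected in Appendix \ref{sec-app}. Simons' inequality $\lambda_1\le-(m-1)$, proved in \cite{Simons}, reads
\begin{equation}\label{eq-simons}
\gamma_1(m-2-\gamma_1)\ge m-1 .
\end{equation}
In particular $\gamma_1>1$.

\subsection{The Hardt--Simon foliation}
The following statement is taken from \cite[Theorems 2.1 and 3.2, and (1.9)]{HS}. A convenient summary is \cite[Section 2]{Niu}.

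\begin{theorem}[Leaves, \cite{HS}]\label{thm-HS}
There are smooth area-minimizing boundaries $S_\pm\subset E_\pm$ with $\dist(0,S_\pm)=1$, such that each ray from the origin in $E_\pm$ meets $S_\pm$ exactly once and transversally. Outside a compact set, $S_\pm$ is the graph over $\bC$ of a function $\pm\psi_\pm$ with
\[
\psi_\pm=(c_\pm+o(1))\,r^{-\gamma_\pm}(\log r)^{\iota_\pm}\varphi_1\quad\text{as }r\to\infty,
\]
where $c_\pm>0$, $\gamma_\pm\in\{\gamma_1,m-2-\gamma_1\}$ and $\iota_\pm\in\{0,1\}$. If $\bC$ is strictly minimizing, then $\gamma_+=\gamma_-=\gamma_1$.
\end{theorem}

Let $h_\pm$ be the continuous $1$-homogeneous function on $\R^n$ which equals $\lambda$ on $\lambda S_\pm$ and vanishes outside $E_\pm$. Then $h_\pm\le r$. Define
\[
\kappa_\pm(\lambda):=c_\pm\lambda^{1+\gamma_\pm}\big(\log(e+\lambda^{-1})\big)^{\iota_\pm},\qquad \rho_\pm:=\kappa_\pm^{-1}.
\]
We drop the subscript $\pm$ for the rest of this subsection. The function $\kappa$ is increasing, $\rho(2d)\le2\rho(d)$, and $\rho(ad)/\rho(d)\to a^{1/(1+\gamma)}$ as $d\to0$ for each $a>0$. Since $\gamma>1$,
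\begin{equation}\label{eq-kappa}
\vartheta^{1+\gamma}\kappa(\lambda)\le\kappa(\vartheta\lambda)\le C\vartheta^2\kappa(\lambda)\qquad\text{for }0<\vartheta\le1 .
\end{equation}
The normalization is such that, on compact subsets of $\bC\setminus\{0\}$, the leaf $\rho(d)S$ has height $d\,(r^{-\gamma}\varphi_1+o(1))$ as $d\to0$.

On $E$ we put $N=Dh/|Dh|$ and $Z=x\cdot N=h/|Dh|>0$. Let $\nabla$ be the gradient along the leaves, and let $A(e,e')=D_eN\cdot e'$ be their second fundamental form. Then $\nabla Z=Ax^T$ and $D_NN=-\nabla\log Z$. By elliptic estimates, the asymptotics in Theorem \ref{thm-HS} may be differentiated. As $Z=(1+o(1))(\psi-r\p_r\psi)$ on the end of $S$, we obtain on $E$ that
\begin{gather}
r^{k+1}|\nabla^kA|\le C_k,\qquad r^k|\nabla^kZ|\le C_kZ,\label{eq-leaf1}\\
Z\le Cr\kappa(h/r),\qquad cr\kappa(h/r)\le\dist(x,\bC)\le Cr\kappa(h/r),\label{eq-leaf2}
\end{gather}
and that
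\begin{equation}\label{eq-leaf3}
x\cdot\nabla\log Z\to-\gamma\qquad\text{as }x\to\infty\text{ in }S .
\end{equation}

\subsection{Trapped solutions}

\begin{definition}[Trapped solution]
Let $I$ be a bounded open interval and $Q=B_1\times I$. A continuous function $u$ on $B_1$ is a \emph{solution in $Q$} if it is a smooth solution of \eqref{eq-mse} on $u^{-1}(I)$, and its epigraph $\{t>u(x)\}$ minimizes perimeter in $Q$. It is \emph{$d$-trapped} if moreover
\[
u\ge\sup I\ \text{ on }\{h_+\ge\rho_+(d)\},\qquad u\le\inf I\ \text{ on }\{h_-\ge\rho_-(d)\}.
\]
For a solution in $Q_1$, we denote by $\cD(u)>0$ the least such $d$.
\end{definition}

Let us put
\[
\bg:=\max\{\gamma_+,\gamma_-\},\qquad\mu:=\tfrac12(\gamma_++\gamma_-).
\]
By \eqref{eq-kappa},
\begin{equation}\label{eq-crude}
\cD(u_\vartheta)\le\vartheta^{-1-\bg}\,\cD(u)\qquad\text{for }0<\vartheta\le1 .
\end{equation}
If $u$ is $d$-trapped, then by \eqref{eq-kappa} and \eqref{eq-leaf2} its epigraph agrees with $E_-\times\R$ in $Q$, outside the set
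\begin{equation}\label{eq-thin}
\{\dist(x,\bC)\le Cd\,r^{-\bg}\}.
\end{equation}
We can therefore apply De Giorgi's regularity theorem \cite{Giusti} and Schauder estimates in balls of radius $cr$. In a compact subset of $Q$, wherever $d\,r^{-1-\bg}$ is small, the epigraph has the form $\{z<w(y,t)\}$, and
\begin{equation}\label{eq-graph}
r^k|\nabla^kw|\le C_kd\,r^{-\bg},\qquad|\cL w|\le Cd^2r^{-3-2\bg},\qquad\p_tw\ge0 .
\end{equation}

\subsection{Main result}
From now on we assume that
\begin{equation}\label{eq-H}
\bg<m/2 .
\end{equation}
Since $\bg\in\{\gamma_1,m-2-\gamma_1\}$, this implies
\begin{equation}\label{eq-H2}
\bg-\gamma_1<2,\qquad\gamma_1\le\mu<1+\gamma_\pm .
\end{equation}
The following is the precise form of Theorem \ref{thm-intro}.

\begin{theorem}[Existence]\label{thm-main}
Under \eqref{eq-H}, there is an entire solution $u$ of \eqref{eq-mse} with $u(0)=0$ such that, as $R\to\infty$,
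\begin{enumerate}[(i)]
\item $\cD(u_R)=R^{-\mu+o(1)}$;
\item the epigraph of $u_R$ converges to $E_-\times\R$ in $L^1_{\rm loc}(\R^{n+1})$;
\item the growth of $u$ is given by \eqref{eq-growth}.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem-hyp}
If $\bC$ is strictly minimizing, then $\bg=\gamma_1\le\frac{m-2}2$ and \eqref{eq-H} holds. If $n=8$, then \eqref{eq-simons} gives $\gamma_1\ge2$. Hence $\bg\le5-\gamma_1\le3<7/2$, and \eqref{eq-H} holds for every $\bC$. Thus Theorem \ref{thm-main} gives the existence part of Theorem \ref{thm-eight}. The other part is De Giorgi's theorem.
\end{remark}

Replacing $u$ by $-u$ and $\nu$ by $-\nu$ exchanges the two sides of $\bC$. We will state most results for one side and use them for both.

\section{Construction of barriers near the axis}\label{sec-barrier}

The leaves never cross $\bC$. To obtain barriers which do, we push the leaves of $E_-$ slightly into $E_+$. A perturbation of degree one serves a similar purpose in \cite{ES}.

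By \eqref{eq-leaf1}, the normal field $N$ on $E_-$ satisfies $|DN|\le C/r$, and it tends to $-\nu$ at $\bC\setminus\{0\}$. So $rN$ extends to a $1$-homogeneous Lipschitz map of $\R^n$. For small $\eps>0$, the map $\Phi_\eps(x)=x-\eps rN$ is then a bi-Lipschitz homeomorphism. Let
\[
h^\eps:=h_-\circ\Phi_\eps^{-1},\qquad E^\eps:=\Phi_\eps(E_-)=\{h^\eps>0\}.
\]
The open cone $E^\eps$ is bounded by $\{z=r\arctan\eps\}$, and it contains $\overline{E_-}\setminus\{0\}$. We define $N^\eps,Z^\eps,A^\eps$ from $h^\eps$ as before, and we put $H^\eps=\tr A^\eps$.

\begin{lemma}[Perturbed leaves]\label{lem-pert}
At points corresponding under $\Phi_\eps$, we have $N^\eps=N+O(\eps)$, $Z^\eps=Z(1+O(\eps))$ and $\nabla\log Z^\eps=\nabla\log Z+O(\eps/r)$. Moreover,
\begin{equation}\label{eq-pert}
r|A^\eps|\le C,\qquad c\eps\le rH^\eps\le C\eps,\qquad h^\eps\le C\big(h_-+r\rho_-(\eps)\big).
\end{equation}
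\end{lemma}

\begin{proof}
Let $B=(\mathrm{Id}-\eps rA)^{-1}$. The vector $N+\eps B\nabla r$ is normal to $\Phi_\eps(S_-)$, and
\[
\Phi_\eps(x)\cdot(N+\eps B\nabla r)=Z-\eps Z^2/r+\eps^2\,x^T\cdot B\nabla Z .
\]
The first three assertions and the bound for $A^\eps$ follow from this and \eqref{eq-leaf1}. Next, $H^\eps=\eps(\Delta_{S_-}+|A|^2)r+O(\eps^2/r)$, and $m-1\le r\Delta_{S_-}r\le m$. Finally, $\dist(\Phi_\eps^{-1}(x),E_+)\le\dist(x,E_+)+C\eps r$. The last inequality in \eqref{eq-pert} follows from this, \eqref{eq-leaf2} and the doubling property of $\rho_-$.
\end{proof}

In the rest of this section, $h$ is any one of $h_+,h_-,h^\eps$, and $E=\{h>0\}$. The symbols $N,Z,A,H$ refer to this $h$, and we set $\eps=0$ in the first two cases. All constants are uniform for small $\eps$. We write $\tr_S$ for the trace over the tangent space of a level set of $h$, and
\[
\cP\omega:=\tr_SD^2\omega+2\nabla\log Z\cdot\nabla\omega .
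\]
The next lemma is the main use of \eqref{eq-H}.

\begin{lemma}\label{lem-zeta}
There is a smooth $2$-homogeneous function $\zeta$ on $E$ such that
\[
r^2\le\zeta\le Cr^2,\qquad|D\zeta|\le Cr,\qquad|D^2\zeta|\le C,\qquad\cP\zeta\ge c .
\]
\end{lemma}

\begin{proof}
Let $\zeta=h^2F(r^2/h^2)$, where $F$ is smooth and convex, $F'>0$, and $F$ is the identity near infinity. The first three properties are clear. For $\eps=0$ we have on $S=\{h=1\}$ that
\[
\cP\zeta=F'(r^2)\,(2m+4\,x\cdot\nabla\log Z)+4F''(r^2)\,|x^T|^2 .
\]
By \eqref{eq-leaf3} and \eqref{eq-H}, the bracket is bounded below by a positive constant outside a compact subset of $S$. It equals $2m$ wherever $x^T=0$. Hence $\cP\zeta\ge c$ if $F''/F'$ is large on a sufficiently long bounded interval. By Lemma \ref{lem-pert}, passing from $h_-$ to $h^\eps$ with the same $F$ changes $\cP\zeta$ by $O(\eps)$.
\end{proof}

Fix a smooth nondecreasing $\chi:[0,\infty)\to[0,2]$ which is the identity on $[0,1]$ and is constant on $[2,\infty)$. Given functions $f(t)>0$ and $g(t)$ on an interval, and $\tau>0$, we define
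\begin{equation}\label{eq-Psi}
\Psi^\pm(x,t):=h(x)\exp\Big(-g(t)\pm\tau\chi\Big(\frac{\zeta(x)}{\tau^2f(t)^2}\Big)\Big)
\end{equation}
for $x\in E$, and $\Psi^\pm=0$ otherwise. These functions are continuous.

\begin{proposition}[Barriers]\label{prop-barrier}
Suppose that $|f'|+|ff''|+|fg'|+|f^2g''|\le\Lambda$, and let $0<\tau\le\tau_0(\Lambda)$. Let $M$ be a smooth minimal hypersurface in $\R^{n+1}$, and let $X\in M\cap(E\times\R)$.
\begin{enumerate}[(a)]
\item If $\Psi^+|_M$ has a local maximum at $X$, then $\zeta>\tau^2f^2$ and $rZ\ge c(\Lambda,\tau)\,\eps f^2$ at $X$.
\item If $\eps=0$ and $\Psi^-|_M$ has a local minimum at $X$, then $\zeta>\tau^2f^2$ at $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\log\Psi^\pm=\log h+\omega$. The derivatives of the term containing $\chi$ are supported in $\{r\le2\tau f\}$. Hence
\begin{equation}\label{eq-omega}
|D\omega|\le\frac{C_\Lambda}f,\qquad|\omega_{tt}|\le\frac{C_\Lambda}{f^2},\qquad|D^2\omega|+|\cP\omega|\le\frac{C_\Lambda}{\tau f^2},
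\end{equation}
where $D$ now includes the $t$-derivative. We claim that at a critical point of $\Psi^\pm|_M$ where $Z|D\omega|\le\frac12$,
\begin{equation}\label{eq-Lap}
\Delta_M\log\Psi^\pm=\frac HZ+\cP\omega+\omega_{tt}+O\big(|D\omega|^2+Z|D\omega||D^2\omega|\big).
\end{equation}

We have $D\log h=N/Z$. For $e,e'$ tangent to the level set of $h$, the Hessian $\mathcal H=D^2\log h$ satisfies
\[
\mathcal H(e,e')=\frac{A(e,e')}Z,\qquad\mathcal H(e,N)=-\frac{\nabla_eZ}{Z^2},\qquad
\mathcal H(N,N)=\frac{x\cdot\nabla\log Z-1}{Z^2}.
\]
The last identity comes from the homogeneity relation $\mathcal H(x,\cdot)=-N/Z$, and it shows that $\mathcal H(N,N)=O(Z^{-2})$. At a critical point, the normal of $M$ is parallel to $N+P$, where
\[
P=\frac{Z(\nabla\omega+\omega_t\,e_{n+1})}{1+ZD_N\omega},\qquad|P|\le2Z|D\omega| .
\]
As $M$ is minimal, $\Delta_M$ is the trace of the ambient Hessian over $(N+P)^\perp$. For $\log h$ this trace is
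\[
\frac HZ+\frac{|P|^2\mathcal H(N,N)-2\mathcal H(N,P)-\mathcal H(P,P)}{1+|P|^2}
=\frac HZ+2\nabla\log Z\cdot\nabla\omega+O(|D\omega|^2),
\]
where we used $Z\le r$ and $|A|+|\nabla\log Z|\le C/r$. For $\omega$ the trace is $\tr_SD^2\omega+\omega_{tt}+O(|P||D^2\omega|)$. This proves \eqref{eq-Lap}.

Suppose that $\zeta\le\tau^2f^2$ at $X$. Then $Z|D\omega|\le C_\Lambda\tau$, and $\pm\cP\omega\ge c/(\tau f^2)$ by Lemma \ref{lem-zeta}. The last two terms in \eqref{eq-Lap} are bounded by $C_\Lambda/f^2$. Also $H\ge0$, and $H=0$ if $\eps=0$. For small $\tau$ this contradicts the second derivative test, in both (a) and (b).

It remains to prove the second inequality in (a). If $Z|D\omega|>\frac12$, then $rZ\ge Z^2\ge c_\Lambda f^2$. Otherwise \eqref{eq-pert}, \eqref{eq-omega} and \eqref{eq-Lap} give $0\ge c\eps/(rZ)-C_\Lambda/(\tau f^2)$.
\end{proof}

\section{Boundary conditions on the axis}\label{sec-limit}

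In this section, $u_k$ is a $d_k$-trapped solution in $Q=B_1\times I$, where $d_k\to0$, and $M_k$ is the part of its graph in $Q$. Let $w_k$ be the functions in \eqref{eq-graph}. After passing to a subsequence, we assume that
\[
u_k(0)\to t_0\in[-\infty,\infty],\qquad w_k/d_k\to w\quad\text{locally smoothly away from the axis.}
\]
We call $w$ the \emph{limit field}. It satisfies
\begin{equation}\label{eq-w}
\cL w=0,\qquad\p_tw\ge0,\qquad-r^{-\gamma_-}\varphi_1\le w\le r^{-\gamma_+}\varphi_1 .
\end{equation}
On $M_k$ we have $h_\pm\le\rho_\pm(d_k)$. If $X_k\in M_k$ converges to a point of $Q$ off the axis, then the normalization of $\rho_+$ gives
\begin{equation}\label{eq-dict}
\frac{h_+(X_k)}{\rho_+(d_k)}\to\Big(\frac{\max\{w,0\}}{r^{-\gamma_+}\varphi_1}\Big)^{\frac1{1+\gamma_+}},
\end{equation}
where the right side is evaluated at the limit point.

\begin{lemma}[Non-concentration]\label{lem-noncon}
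Let $\alpha\ge0$, and suppose that $w\le\alpha r^{-\gamma_+}\varphi_1$ in an open set $O\subset Q$. Then $h_+\le(\alpha^{1/(1+\gamma_+)}+o(1))\rho_+(d_k)$ on $M_k\cap K$, for each compact $K\subset O$.
\end{lemma}

\begin{proof}
By \eqref{eq-dict}, it suffices to consider points $X_k\in M_k$ converging to some $(0,t_1)\in O$. Fix $\delta>0$ with $\{0\}\times[t_1-\delta,t_1+\delta]\subset O$. In \eqref{eq-Psi} take $h=h_+$, $f=1$, $g=L(t-t_1)^2$, and $\tau$ small depending on $L$. If $r_1$ is small, Proposition \ref{prop-barrier}(a) shows that the maximum of $\Psi^+$ on $M_k\cap\{r\le r_1,\ |t-t_1|\le\delta\}$ is attained where $r=r_1$ or $|t-t_1|=\delta$. By \eqref{eq-dict},
\[
\limsup_{k\to\infty}\frac{h_+(X_k)}{\rho_+(d_k)}\le e^{2\tau}\max\big\{\alpha^{\frac1{1+\gamma_+}},\,e^{-L\delta^2}\big\}.
\]
Now let $\tau\to0$ and then $L\to\infty$.
\end{proof}

The next lemma converts the mere positivity of $w$ into a lower bound of the full size $\rho_+(d_k)$.

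\begin{lemma}[Separation from the axis]\label{lem-sep}
Suppose that $t_1\in I$ and that $w>0$ near $(0,t_1)$. Then there is $c>0$ such that, for large $k$,
\begin{equation}\label{eq-sep}
u_k<t_1-c\qquad\text{on }B_c\cap\{h_+<c\rho_+(d_k)\}.
\end{equation}
In particular $t_0<t_1$. Near $(0,t_1)$ we have $h_+\ge c\rho_+(d_k)$ on $M_k$, and $w\ge c^{1+\gamma_+}r^{-\gamma_+}\varphi_1$.
\end{lemma}

\begin{proof}
Let $w>0$ on $\{0<r<\delta,\ |t-t_1|<4\delta\}\subset Q$, where $\delta<1$. Below, $\tau=\tau_0(12)$.

\smallskip
\noindent{\bf Step 1.} We first show that $M_k$ lies in $E_+\times\R$ near $(0,t_1)$. Let $\eta>0$ and $r_1\in(0,\delta)$ be small constants, to be fixed in this order. Since $w>0$ on $\{r=r_1\}$, there is $c_1>0$ such that, with $\eps=c_1d_k$ and $k$ large,
\[
h^\eps=0\qquad\text{on }M_k\cap\{r=r_1,\ |t-t_1|\le3\delta\}.
\]
Apply Lemma \ref{lem-noncon} on the negative side with $\alpha=0$. It gives $h_-=o(\rho_-(\eps))$ on $M_k\cap\{r\le r_1,\ |t-t_1|\le3\delta\}$. By \eqref{eq-pert}, for large $k$ we have $h^\eps\le Cr_1\rho_-(\eps)$ on this set, where $C$ depends only on $\bC$.

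Fix $t_2$ with $|t_2-t_1|\le2\delta$, and let $K=M_k\cap\{r\le r_1,\ |t-t_2|\le\delta\}$. For $a\in(0,1]$, let $\Psi^+_a$ be the function \eqref{eq-Psi} with
\[
h=h^\eps,\qquad f=\sqrt{a^2+(t-t_2)^2},\qquad g=\log f .
\]
If $r_1$ is small compared with $\eta\delta$, then $\Psi_a^+<\eta\rho_-(\eps)$ on the boundary of $K$ for every $a$, and on all of $K$ for $a=1$. Suppose that $\max_K\Psi_a^+=\eta\rho_-(\eps)$ for some $a$. At a maximum point we have $h^\eps\le\eta\rho_-(\eps)f$, while Proposition \ref{prop-barrier}(a) gives $r\ge cf$ and $rZ^\eps\ge c\eps f^2$. On the other hand, if $\eta\le c$, then Lemma \ref{lem-pert}, \eqref{eq-leaf2} and \eqref{eq-kappa} give
\[
rZ^\eps\le Cr^2\kappa_-\Big(\frac{\eta f}r\,\rho_-(\eps)\Big)\le C\eta^2\eps f^2 .
\]
This is a contradiction if $\eta$ is small, depending only on $\bC$. By continuity, $\Psi^+_a<\eta\rho_-(\eps)$ on $K$ for all $a$. Letting $a\to0$, we get $h^\eps=0$ on $K\cap\{t=t_2\}$.

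Thus $M_k':=M_k\cap\{r\le r_1,\ |t-t_1|<2\delta\}$ is disjoint from $E^\eps\times\R$. It is also disjoint from the axis. Indeed, a tangent plane of $M_k$ contains a hyperplane of $\R^n\times\{0\}$, which meets $\Sigma$ because linear functions have mean zero on $\Sigma$. As $\Sigma$ lies in the open cone $E^\eps$, a smooth hypersurface through a point of the axis meets $E^\eps\times\R$ arbitrarily near that point. By \eqref{eq-leaf2}, we conclude that
\begin{equation}\label{eq-step1}
h_+\ge c\,r\rho_+(d_k)>0\qquad\text{on }M_k' ,
\end{equation}
with $c$ independent of $k$.

\smallskip
\noindent{\bf Step 2.} We remove the factor $r$ from \eqref{eq-step1}. Let $|t_2-t_1|\le\delta$, and fix $\delta_1\in(0,\delta)$ with $\tau\delta_1^2<r_1$. In \eqref{eq-Psi} take $h=h_+$, $f=\delta_1^2-(t-t_2)^2$ and $g=\log f$. Consider the compact set
\[
K=M_k'\cap\{|t-t_2|\le\delta_1,\ \zeta\le\tau^2f^2\}.
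\]
Since $M_k'$ misses the axis, $f>0$ on $K$. If $K$ is not empty, Proposition \ref{prop-barrier}(b) shows that $\min_K\Psi^-$ is attained where $\zeta=\tau^2f^2$. At such a point $r\ge cf$, so $\Psi^-\ge c\rho_+(d_k)$ by \eqref{eq-step1}. Hence $h_+\ge cf\rho_+(d_k)$ on $K$. Where $\zeta>\tau^2f^2$, the same inequality follows directly from \eqref{eq-step1}.

We choose $t_2=t_1-\delta$. For small $c$, it follows that $u_k\ne t_2$ on $B_{r_1}\cap\{h_+<c\rho_+(d_k)\}$. This set is star-shaped, and it contains points of $E_-$ where $u_k\le\inf I$. So $u_k<t_2$ on it, which gives \eqref{eq-sep}. The last assertion follows from \eqref{eq-dict}.
\end{proof}

Let us now decompose the limit field as
\[
w=v(r,t)\,\varphi_1+\sum_{j\ge2}V_j(r,t)\,r^{-\gamma_j}\varphi_j ,
\]
and write $w^{\ge l}$ for the sum of the terms with $j\ge l$.

\begin{lemma}[Higher modes]\label{lem-high}
For $j,l\ge2$, the function $V_j$ is regular along $\{0\}\times I$, and locally $|w^{\ge l}|\le Cr^{-\gamma_l}$. If $(t_1-1,t_1+1)\subset I$, then $|V_j|\le C_j$ on $\{|t-t_1|\le\frac12\}$, and $|w^{\ge l}|\le C_lr^{-\gamma_l}$ on $\{r\le\frac14,\ |t-t_1|\le\frac14\}$. Here $C_j$ depends only on $\bC$ and $j$.
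\end{lemma}

\begin{proof}
Let $\beta=m-1-2\gamma_l>1$. The function $V=r^{\gamma_l}\|w^{\ge l}(r\,\cdot,t)\|_{L^2(\Sigma)}$ satisfies $L_\beta V\ge0$ where it is positive. By \eqref{eq-w},
\[
r^{\beta-1}V\le r^{m-2-\gamma_l-\bg}\le r^{\gamma_1-\gamma_l},
\]
which tends to zero with $r$. So Lemma \ref{lem-app}(c) bounds $V$. The pointwise estimate follows from elliptic estimates at scale $r$. As $|V_l|\le V$, Lemma \ref{lem-app}(b) shows that $V_l$ is regular.
\end{proof}

Since $\gamma_2<\gamma_1$, it follows that near the axis
\begin{equation}\label{eq-lead}
w=\big(v+o(r^{-\gamma_1})\big)\varphi_1 .
\end{equation}

\begin{proposition}[Boundary condition]\label{prop-axis}
Let $t\in I$ and $\pm(t-t_0)>0$. Then $r^{\gamma_\pm}v$, which solves $L_{m-1-2\gamma_\pm}(r^{\gamma_\pm}v)=0$, is regular at $(0,t)$. Moreover $\pm r^{\gamma_\pm}v\ge0$ at that point.
\end{proposition}

\begin{proof}
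We treat $I_+=I\cap(t_0,\infty)$. By Lemma \ref{lem-sep} on the negative side,
\begin{equation}\label{eq-notneg}
\text{there is no $t\in I_+$ such that $w<0$ near $(0,t)$.}
\end{equation}
In view of \eqref{eq-lead}, the sign condition therefore follows from regularity. If $\bg=\gamma_1$, then $r^{\gamma_1}v$ is bounded, and Lemma \ref{lem-app}(b) applies. So we assume that $\bg=m-2-\gamma_1>\gamma_1$, and we put
\[
b=\bg-\gamma_1\in(0,2),\qquad U=r^{\bg}v,\qquad V=r^{\gamma_1}v=r^{-b}U .
\]
Then $L_{1-b}U=0$, $L_{1+b}V=0$, $|U|\le1$ and $\p_tU\ge0$.

\smallskip
\noindent{\bf Step 1.} Let $q_*(t)$ and $q^*(t)$ be the lower and upper limits of $U$ at the point $(0,t)$. We claim that
\begin{equation}\label{eq-trace}
q^*(t_1)\le q_*(t_2)\qquad\text{if }t_1<t_2 .
\end{equation}
Fix a small $\delta>0$. As $\p_tU\ge0$, there are $r_i\downarrow0$ and $\eta_i\downarrow0$ with $U(r_i,t)\ge q^*(t_1)-\eta_i$ for $|t-t_2|\le\delta$. The maximum principle on $[r_{i'},r_i]\times[t_2-\delta,t_2+\delta]$ gives
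\[
U\ge q^*(t_1)-\eta_i-\frac2{\delta^2}\Big((t-t_2)^2+\frac{r_i^2-r^2}{2-b}\Big),
\]
because the right side is a solution. Letting $i'\to\infty$ and then $i\to\infty$ proves \eqref{eq-trace}. Consequently $q_*=q^*$ outside a countable set. By \eqref{eq-notneg} and \eqref{eq-trace}, we also have $q_*\ge0$ on $I_+$.

\smallskip
\noindent{\bf Step 2.} Suppose that $q^*=0$ on an open interval $I'\subset I_+$. Then $V=o(r^{-b})$, and $V$ is regular along $I'$ by parts (c) and (b) of Lemma \ref{lem-app}. If $\gamma_+=\gamma_1$, then $U\le r^b$, so we may take $I'=I_+$ and the proof is complete.

Let $\gamma_+=\bg$. For $t\in I'$, the inequality $V(0,t)<0$ is excluded by \eqref{eq-notneg}. The inequality $V(0,t)>0$ would give $q_*(t)>0$ by Lemma \ref{lem-sep}. Hence $V$ vanishes on $\{0\}\times I'$, and $v\equiv0$ by Lemma \ref{lem-app}(a). By \eqref{eq-trace}, the only remaining case is that $\gamma_+=\bg$ and $q_*>0$ on $I_+$.

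\smallskip
\noindent{\bf Step 3.} Consider a small closed half-disc in the $(r,t)$-plane with diameter in $\{0\}\times I_+$, such that $q_*=q^*$ at both ends of the diameter. Let $\tilde U$ be the regular solution which agrees with $U$ on the semicircle. It suffices to show that $U=\tilde U$.

Suppose that $U>\tilde U$ somewhere. The function $r^b$ is a solution. So for small $\eta>0$, the upper semicontinuous extension of $U-\tilde U+\eta r^b$ attains its maximum at an interior point $(0,t_1)$ of the diameter. As $b<2$, \eqref{eq-lead} shows that near this point
\begin{equation}\label{eq-touch}
w\le\big(q(t)-\tfrac\eta2r^b\big)r^{-\gamma_+}\varphi_1,
\end{equation}
where $q$ is smooth and $q(t_1)=q^*(t_1)>0$. Fix a small $\delta>0$. In \eqref{eq-Psi} take
\[
h=h_+,\qquad f=1,\qquad g=\frac{\log q}{1+\gamma_+}+L(t-t_1)^2,
\]
with $L$ so large that $e^g\ge2$ for $|t-t_1|=\delta$. Fix an admissible $\tau$, and let
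\[
K=M_k\cap\{r\le r_1,\ |t-t_1|\le\delta\}.
\]
For small $r_1$ we have $\Psi^+=h_+e^{-g+\zeta/\tau}$ on $K$. By \eqref{eq-dict} and \eqref{eq-touch}, the ratio $\Psi^+/\rho_+(d_k)$ is bounded on the boundary of $K$ by
\[
\max\{\tfrac12,\,1-cr_1^b\}\,e^{Cr_1^2/\tau}+o(1).
\]
Since $b<2$, we can fix $r_1$ so that this is at most $1-c'$ for some $c'>0$ and all large $k$. Proposition \ref{prop-barrier}(a) gives $h_+\le(1-c')e^g\rho_+(d_k)$ on $K$. By \eqref{eq-dict} we obtain $q^*(t_1)<q(t_1)$, a contradiction.

Suppose next that $U<\tilde U$ somewhere. In the same way we find $t_1$, and a smooth $q$ with $q(t_1)=q_*(t_1)>0$, such that $w\ge(q(t)+\frac\eta2r^b)r^{-\gamma_+}\varphi_1$ near $(0,t_1)$. By Lemma \ref{lem-sep}, $h_+\ge c_2\rho_+(d_k)$ on $M_k$ near that point. We now take $g=\frac{\log q}{1+\gamma_+}-L(t-t_1)^2$, with $e^g\le c_2/2$ for $|t-t_1|=\delta$. On the boundary of $K$, the ratio $\Psi^-/\rho_+(d_k)$ is at least
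\[
\min\{2,\,1+cr_1^b\}\,e^{-Cr_1^2/\tau}-o(1)\ge1+c' .
\]
Proposition \ref{prop-barrier}(b) and \eqref{eq-dict} give $q_*(t_1)>q(t_1)$, which is again a contradiction.
\end{proof}

The boundary value problem in Proposition \ref{prop-axis} can be solved by separation of variables. Let $\xi=t/s$ and $\alpha_\pm=\frac{m-2}2-\gamma_\pm$. By \eqref{eq-H}, $\alpha_\pm>-1$. Let $P_l$ be the orthonormal Jacobi polynomials for the weight $(1-\xi)^{\alpha_+}(1+\xi)^{\alpha_-}$ on $[-1,1]$, with $P_l(1)>0$; see \cite{Szego}. Note that $P_1(-1)<0$. Set
\[
v_0:=(s-t)^{-\gamma_+/2}(s+t)^{-\gamma_-/2}.
\]

\begin{corollary}[Expansion]\label{cor-exp}
Let $I=(-1,1)$ and $t_0=0$. Then
\begin{equation}\label{eq-exp}
v=v_0\sum_{l\ge1}y_l\,s^lP_l(\xi)\qquad\text{for }s<1,
\end{equation}
where $|y_l|\le C(3/2)^l$, and $y_1>0$ unless $v\equiv0$. For $s\le\frac12$,
\begin{equation}\label{eq-vbound}
\pm v\le C(y_1+s)\,s^{1+\gamma_\pm-\mu}\,r^{-\gamma_\pm}.
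\end{equation}
The constants depend only on $\bC$.
\end{corollary}

\begin{proof}
Since $r^2=(s-t)(s+t)$, Proposition \ref{prop-axis} says that $Y=v/v_0$ is a smooth function of $(s,\xi)\in(0,1)\times[-1,1]$, and that
\begin{equation}\label{eq-signs}
Y(s,1)\ge0\ge Y(s,-1).
\end{equation}
A computation in the parabolic coordinates $s\pm t$ gives $\cL(v_0\varphi_1)=0$. Therefore
\[
s^2Y_{ss}+(m-2\mu)sY_s+\mathcal JY=0,
\]
where $\mathcal J$ is the Jacobi differential operator of our weight, so that $\mathcal JP_l=-l(l+m-1-2\mu)P_l$. The coefficient of $P_l$ in $Y$ is thus a combination of $s^l$ and $s^{2\mu+1-m-l}$. The second function is replaced by $\log s$ if $l=0$ and $2\mu=m-1$.

By \eqref{eq-w} and \eqref{eq-H}, the weighted $L^2$-norm of $Y(s,\cdot)$ is at most $Cs^{\mu-\bg}$. For $l\ge1$ we have $2\mu+1-m-l<\mu-\bg$, so the second solution does not occur. The same bound at $s=2/3$ gives the estimate for $y_l$. As $\|P_l\|_{C^1}$ grows polynomially in $l$, the terms with $l\ge1$ add up to $O(s)$. If the term with $l=0$ were not zero, it would dominate them as $s\to0$, because $2\mu+1-m<1$. This would contradict \eqref{eq-signs}, and so \eqref{eq-exp} holds.

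By \eqref{eq-signs}, $y_1\ge0$. Suppose that the first nonzero coefficient is $y_l$, with $l\ge2$. Rescaling the inequality $\p_tv\ge0$, we find that $\p_t(v_0s^lP_l)$ does not change sign. This derivative is a homogeneous solution which is regular in the sense of Proposition \ref{prop-axis}, and hence it is a multiple of $v_0s^{l-1}P_{l-1}$. Since $P_{l-1}$ changes sign, the derivative vanishes. So $r^{l-\mu}\varphi_1$ is a Jacobi field. This is impossible, since $l-\mu\ge2-\bg>-\gamma_1$.

Finally, $|\p_\xi Y|\le C(y_1+s)s$ for $s\le\frac12$. With \eqref{eq-signs} this gives $\pm Y\le C(y_1+s)s(1\pm\xi)$. Since $|\gamma_+-\gamma_-|<2$, we obtain \eqref{eq-vbound}.
\end{proof}

\section{Coefficients of Jacobi fields across scales}\label{sec-coeff}

Let us introduce the Jacobi fields and rates
\[
W_1=v_0\,sP_1(\xi)\,\varphi_1,\quad\mu_1=\mu,\qquad\qquad W_j=r^{-\gamma_j}\varphi_j,\quad\mu_j=1+\gamma_j\quad(j\ge2).
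\]
Thus $W_1$ is the field \eqref{eq-ansatz}, and $W_j$ is homogeneous of degree $1-\mu_j$. The fields which compete with $W_1$ at small scales are indexed by the finite, possibly empty, set
\[
J:=\{j\ge2:\mu_j\ge\mu\}.
\]
Let $j_*$ be the least $j\ge2$ outside $J$, and put $\mu':=\max\{\mu-1,\gamma_2,\mu_{j_*}\}$. Then $\mu'<\mu$.

Fix a nonzero function $0\le\phi\in C_c^\infty((\frac14,\frac12))$. For a continuous function $u$ on $B_1$ and $j\in\{1\}\cup J$, define
\[
p_j(u):=\frac{\langle u,\phi(s)W_j\rangle}{\int_{\bC\times\R}\phi(s)W_j^2},\qquad
\langle u,G\rangle:=\int_{Q_1}\big(\mathbf 1_{\{t>u(x)\}}-\mathbf 1_{E_-}(x)\big)\,G\,dx\,dt .
\]
These functionals are continuous under uniform convergence of $u$. If $u$ is $d$-trapped and $|G|\le r^{-\bg}$, then by \eqref{eq-thin} and \eqref{eq-H},
\begin{equation}\label{eq-tail}
|\langle u,G\,\mathbf 1_{\{r\le a\}}\rangle|\le Cd\,a^{m-2\bg}\qquad\text{for }0<a\le1.
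\end{equation}
In the setting of Corollary \ref{cor-exp}, put $c_1=y_1$, and $c_j=V_j(0,0)$ for $j\in J$. We combine \eqref{eq-tail} with the orthogonality of the $P_l$ and the mean value property in Lemma \ref{lem-app}(a). This gives, for each $\theta\in(0,1]$,
\begin{equation}\label{eq-plimit}
d_k^{-1}\,p_j\big((u_k)_\theta\big)\to\theta^{-\mu_j}c_j\qquad(j\in\{1\}\cup J).
\end{equation}

\begin{proposition}[One step]\label{prop-step}
There is $C_0=C_0(\bC)$ with the following property. For $\theta\in(0,\frac1{12})$ and $\eta>0$, there are $d_0,c>0$ such that every solution $u$ in $Q_1$ with $u(0)=0$ and $d:=\cD(u)\le d_0$ satisfies
\begin{enumerate}[(a)]
\item $|p_1(u)|\le C_0d$ and $|p_1(u_\theta)-\theta^{-\mu}p_1(u)|\le\eta d$;
\item $\cD(u_\theta)\le C_0\big(\sum_{j\in\{1\}\cup J}|p_j(u_\theta)|+\theta^{-\mu'}d\big)$;
\item if $p_1(u)\ge C_0\theta d$, then $\pm u<\theta$ on $B_{c\rho_\pm(d)}$.
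\end{enumerate}
\end{proposition}

\begin{proof}
The first bound in (a) is \eqref{eq-tail}. For the rest we argue by contradiction. It suffices to verify the assertions for large $k$ along a sequence as in Corollary \ref{cor-exp}, where $d_k=\cD(u_k)$, and where $c$ may depend on the sequence. The second bound in (a) then follows from \eqref{eq-plimit}.

By Lemma \ref{lem-high} and Lemma \ref{lem-app}(a), we have $|V_j-c_j|\le Cs$ in $Q_{2\theta}$ for $j\in J$. Together with \eqref{eq-vbound}, \eqref{eq-H2} and the bound for $w^{\ge j_*}$, this yields
\[
\pm w\le\Gamma\,\theta^{1+\gamma_\pm}r^{-\gamma_\pm}\varphi_1\quad\text{in }Q_{2\theta},\qquad
\Gamma:=C\Big(\sum_{j\in\{1\}\cup J}\theta^{-\mu_j}|c_j|+\theta^{-\mu'}\Big).
\]
By Lemma \ref{lem-noncon}, $h_\pm<\theta\rho_\pm(2\Gamma d_k)$ on $M_k\cap\overline{Q_\theta}$ for large $k$. Each point of $Q_\theta\cap\{h_\pm\ge\theta\rho_\pm(2\Gamma d_k)\}$ can be joined radially to $\{r=\theta\}$ without meeting $M_k$, and there the epigraph is $\{z<w_k\}$. So $\pm(u_k(x)-t)>0$ at all such points. This means that $\cD((u_k)_\theta)\le2\Gamma d_k$, and (b) follows from \eqref{eq-plimit}.

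In (c) we have $y_1\ge C_0\theta$. If $C_0$ is large, then \eqref{eq-exp} shows that $\pm v/v_0>0$ at the point $(0,\pm\theta)$. By \eqref{eq-lead}, $\pm w>0$ near that point. Now (c) follows from Lemma \ref{lem-sep}, since $h_\pm\le r$.
\end{proof}

If $\mu_j=\mu$ for some $j\in J$, errors of size $\eta d$ could accumulate over many scales. We therefore need a better estimate for these coefficients.

\begin{lemma}[Error estimate]\label{lem-error}
There is $\sigma=\sigma(\bC)>0$ with the following property. If $\theta\in(0,1)$, and $u$ is a solution in $Q_1$ with $d=\cD(u)$ small, then
\[
|p_j(u_\theta)-\theta^{-\mu_j}p_j(u)|\le C_\theta\,d^{1+\sigma}\qquad\text{for }j\in J .
\]
\end{lemma}

\begin{proof}
By a change of variables, $\theta^{\mu_j}p_j(u_\theta)-p_j(u)$ is a fixed multiple of $\langle u,\tilde\phi(s)W_j\rangle$, where
\[
\tilde\phi(s)=\theta^{2\gamma_j-m-1}\phi(s/\theta)-\phi(s),\qquad\int_0^\infty\tilde\phi(s)\,s^{m-2\gamma_j}ds=0 .
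\]
Hence the equation $F''+(m-2\gamma_j)F'/s=\tilde\phi$ has a solution which is constant near $0$ and vanishes for $s\ge\frac12$. The function $G=F(s)W_j$ satisfies $\cL G=\tilde\phi W_j$ on $\bC\times\R$.

Let $\chi_a(r)$ be a standard cutoff which vanishes for $r\le a$ and equals $1$ for $r\ge2a$. Suppose that $d\,a^{-1-\bg}$ is small, and let $w$ be the graph function in \eqref{eq-graph}. By \eqref{eq-graph} and \eqref{eq-tail},
\[
\langle u,\tilde\phi W_j\rangle=\int_{\bC\times\R}\chi_aw\,\cL G+O\big(d\,a^{m-2\bg}+d^2a^{-L}\big),
\]
where $L\ge1+\bg$ is a large exponent depending only on $\bC$. We integrate by parts. The term with $\cL w$ is $O(d^2a^{-L})$, by \eqref{eq-graph}. The terms with derivatives of $\chi_a$ are $O(d\,a^{m-2-\bg-\gamma_j})$, and $m-2-\bg-\gamma_j\ge\gamma_1-\gamma_2>0$. The choice $a=d^{1/(2L)}$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

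We first construct a family of solutions on bounded domains. For $\mathbf a\in\R^J$ let $\varphi_{\mathbf a}=\sum_{j\in J}a_j\varphi_j$. Fix $a_0>0$ such that $|\varphi_{\mathbf a}|\le\varphi_1/4$ on $\Sigma$ for all $\mathbf a$ in the cube $\mathcal K=[-a_0,a_0]^J$. If $J$ is empty, $\mathcal K$ is a point.

\begin{proposition}[Initial family]\label{prop-family}
There is $c_*>0$ with the following property. For all small $d>0$, there are $d$-trapped solutions $u^{d,\mathbf a}$ in $Q_1$, which depend continuously on $\mathbf a\in\mathcal K$ in the uniform norm, such that
\[
u^{d,\mathbf a}(0)=0,\qquad p_1(u^{d,\mathbf a})\ge c_*d,\qquad\pm p_j(u^{d,\mathbf a})\ge c_*d\quad\text{if }j\in J\text{ and }a_j=\pm a_0 .
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Let $T$ be a large constant, to be fixed independently of $d$. Consider the star-shaped domain
\[
\Omega=B_1\cap\{h_+<\rho_+(d)\}\cap\{h_-<\rho_-(d)\}.
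\]
For small $d$, the set $\overline\Omega\cap\p B_1$ is a band $\{z_-(y)\le z\le z_+(y)\}$ over $\Sigma$, with $z_\pm=\pm d(\varphi_1+o(1))$. We prescribe the boundary value $\pm T$ on $\rho_\pm(d)S_\pm$. On the band we prescribe the function which is piecewise linear in $z$ and takes the values $-T,-1,1,T$ at
\[
z=z_-,\qquad d(\varphi_{\mathbf a}-\tfrac12\varphi_1),\qquad d(\varphi_{\mathbf a}+\tfrac12\varphi_1),\qquad z_+ ,
\]
respectively. The domain $\Omega$ is the intersection of three smooth domains whose boundaries have nonnegative mean curvature. The barriers of Jenkins--Serrin \cite{JS} are local; see \cite[Sections 14.3 and 14.5]{GT}. So they are available at every point of $\p\Omega$, and Perron's method gives a solution $\hat u\in C^\infty(\Omega)\cap C(\overline\Omega)$ of \eqref{eq-mse} with these boundary values. By the maximum principle, $|\hat u|<T$ in $\Omega$, and $\hat u$ depends continuously on $\mathbf a$. We extend $\hat u$ to $B_1$ by the constants $\pm T$.

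Then $\hat u$ is a $d$-trapped solution in $Q=B_1\times(-T,T)$. Only the minimizing property needs comment. In $Q$, the epigraph lies between the minimizing sets $\{h_->\rho_-(d)\}\times\R$ and $\{h_+<\rho_+(d)\}\times\R$. Truncating a competitor by these two sets does not increase its perimeter. After truncation it differs from the epigraph only over $\Omega$, where the unit normal of the graph is a calibration. To have a field which is smooth up to $\p\Omega$, one evaluates this normal at $\lambda x$ and lets $\lambda\uparrow1$.

We define $u^{d,\mathbf a}=\hat u-\hat u(0)$.

\smallskip
\noindent{\bf Step 2.} Consider any sequence $d_k\to0$, $\mathbf a_k\to\mathbf a$, and apply Section \ref{sec-limit} to the corresponding functions $\hat u_k$. We claim that the limit field attains on $\{r=1,\ |t|<T\}$ the boundary values
\[
w_0=g_1(t)\varphi_1+g_2(t)\varphi_{\mathbf a}.
\]
Here $g_1$ and $g_2$ are piecewise linear. At $t=-T,-1,1,T$, the function $g_1$ takes the values $-1,-\frac12,\frac12,1$, and $g_2$ takes the values $0,1,1,0$.

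Let $X_0$ be such a boundary point. On a small closed neighborhood $\mathcal N$ of $X_0$ in $(\bC\cap\overline{B_1})\times\R$ there is a smooth barrier $\psi$, with $\cL\psi\le-1$, $\psi(X_0)=0$ and $\psi>0$ elsewhere. Fix $C_1$ larger than the supremum of $r^{-\bg}\varphi_1+1$ on $\mathcal N$. Given $\eta\in(0,1)$, choose $L$ large. Then for large $k$, the graphs of
\[
d_k(\alpha+L\psi),\qquad w_0(X_0)+\eta\le\alpha\le C_1,
\]
are strict supersolutions which lie above $\overline{M_k}$ over $\p\mathcal N$. For $\alpha=C_1$ the graph lies above $M_k$ over all of $\mathcal N$. Decreasing $\alpha$, we obtain $w\le w_0(X_0)+\eta+L\psi$ from the maximum principle. The lower bound is proved in the same way, and the claim follows.

\smallskip
\noindent{\bf Step 3.} We claim that $|t_0|\le1+2L_0$ for some $L_0=L_0(\bC)$, provided that $T\ge4(1+2L_0)$. Suppose that $t_0>1+2L_0$. By Proposition \ref{prop-axis}, $r^{\gamma_-}v$ is regular and nonpositive on $\{0\}\times[1,1+2L_0]$. It is at least $-1$ everywhere, and at least $\frac12$ on $\{r=1,\ t\ge1\}$. For large $L_0$, Lemma \ref{lem-app}(d) shows that it is positive at $(0,1+L_0)$, which is a contradiction. The case $t_0<-1-2L_0$ is symmetric.

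Hence for large $k$ the functions $u^{d_k,\mathbf a_k}$ are $d_k$-trapped solutions in $Q_1$, with limit field $w(\cdot,t_0+\cdot)$. By Step 2, $v\not\equiv0$. So Corollary \ref{cor-exp} and \eqref{eq-plimit} show that $p_1(u^{d_k,\mathbf a_k})/d_k$ has a positive limit.

Suppose that $a_j=a_0$. For $|t-t_0|\le T/4$ we have $V_j(1,t)\ge a_0/2$. On this range, Lemma \ref{lem-high} gives $|V_j|\le C_j$, with $C_j$ independent of $T$. If $T=T(\bC)$ is large, Lemma \ref{lem-app}(d) yields $V_j(0,t_0)>0$. Thus $p_j(u^{d_k,\mathbf a_k})/d_k$ has a positive limit. The case $a_j=-a_0$ is symmetric. Since the sequence was arbitrary, the proposition follows by compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
{\bf Step 1.} We fix the constants and describe the iteration. Split $J$ into $J_0=\{j\in J:\mu_j=\mu\}$ and $J_1=\{j\in J:\mu_j>\mu\}$. Let
\[
A_0=\max\{c_*^{-1},\,2C_0(1+|J|)\},\qquad\eta_0=c_*/C_0\le1 .
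\]
Choose $\theta\in(0,\frac1{12})$ so small that
\begin{equation}\label{eq-theta}
\begin{gathered}
C_0\theta\le A_0^{-1},\qquad4C_0\theta^{\mu-\mu'}\le1,\qquad\theta^{-\mu}\ge4,\qquad(\theta^{-\mu}/2)^\sigma\ge3,\\
\theta^{\mu-\mu_j}\ge8\ \ (j\in J_1),\qquad\theta^{-1}(\theta^\mu/2)^{\frac1{1+\gamma_\pm}}>1 .
\end{gathered}
\end{equation}
The last condition can be met because of \eqref{eq-H2}. Next we choose $\eps_1>0$ small, depending on these constants, and we let $d$ be much smaller than $\eps_1$. For $u=u^{d,\mathbf a}$ and $i\ge0$, put
\[
D_i=\cD(u_{\theta^i}),\qquad b_i=p_1(u_{\theta^i}),\qquad\mathbf p_i=\big(p_j(u_{\theta^i})\big)_{j\in J_1}.
\]

\begin{claim}\label{claim}
Suppose that $p_j(u)=0$ for all $j\in J_0$, and that $b_i\le\eps_1$ and $|\mathbf p_i|\le\eta_0\max\{b_i,c_*d\}$ for all $i\le k$. Then for all $i\le k$,
\begin{equation}\label{eq-ind}
b_i\ge c_*d,\qquad D_i\le A_0b_i,\qquad\tfrac12\theta^{-\mu}b_i\le b_{i+1}\le2\theta^{-\mu}b_i .
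\end{equation}
If moreover $|\mathbf p_k|\ge\eta_0b_k/2$, then $|\mathbf p_{k+1}|>\eta_0b_{k+1}$ and $\mathbf p_{k+1}\cdot\mathbf p_k>0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim}]
Let $x_i=\max_{j\in J_0}|p_j(u_{\theta^i})|/b_i$, with $x_i=0$ if $J_0$ is empty. We prove by induction that $b_i\ge c_*d$, $D_i\le A_0b_i$ and $x_i\le C_2b_i^\sigma$, where $C_2=C_\theta A_0^{1+\sigma}$. For $i=0$ this follows from Proposition \ref{prop-family}.

Assume it for some $i\le k$. Since $\eps_1$ is small, Proposition \ref{prop-step}(a) gives the last assertion in \eqref{eq-ind}. Lemma \ref{lem-error} and \eqref{eq-theta} then give
\[
x_{i+1}\le2x_i+C_2b_i^\sigma\le3C_2b_i^\sigma\le C_2b_{i+1}^\sigma .
\]
If $i+1\le k$, then $x_{i+1}\le1$ and $|\mathbf p_{i+1}|\le b_{i+1}$. By Proposition \ref{prop-step}(b),
\[
D_{i+1}\le C_0(1+|J|)\,b_{i+1}+2C_0A_0\theta^{\mu-\mu'}b_{i+1}\le A_0b_{i+1}.
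\]
This completes the induction.

By Lemma \ref{lem-error}, $\mathbf p_{k+1}$ differs by $O(b_k^{1+\sigma})$ from the image of $\mathbf p_k$ under a diagonal matrix with entries at least $8\theta^{-\mu}$. If $|\mathbf p_k|\ge\eta_0b_k/2$, it follows that $\mathbf p_{k+1}\cdot\mathbf p_k>0$ and $|\mathbf p_{k+1}|\ge3\theta^{-\mu}\eta_0b_k>\eta_0b_{k+1}$.
\end{proof}

\noindent{\bf Step 2.} We select the parameter $\mathbf a$. Let $\hat\chi:[0,\infty)\to[0,1]$ be equal to $1$ on $[0,\frac12]$, linear on $[\frac12,1]$, and equal to $0$ on $[1,\infty)$. The quantities
\[
\hat b_i=\max\{b_i,c_*d\},\qquad n_i=\max\Big\{\frac{\hat b_i}{\eps_1},\frac{|\mathbf p_i|}{\eta_0\hat b_i}\Big\},\qquad\chi_i=\hat\chi(n_i)
\]
are continuous functions of $\mathbf a\in\mathcal K$. Fix $k_d$ with $2^{k_d}c_*d>\eps_1$. We define a continuous map $\mathbf F:\mathcal K\to\R^J$ by
\[
F_j=p_j(u^{d,\mathbf a})\quad(j\in J_0),\qquad(F_j)_{j\in J_1}=\sum_{i=0}^{k_d+1}\chi_0\cdots\chi_{i-1}(1-\chi_i)\,\mathbf p_i .
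\]
If $a_j=\pm a_0$ for some $j\in J_1$, then $|\mathbf p_0|\ge c_*d\ge\eta_0b_0$. In this case $\chi_0=0$, and the sum equals $\mathbf p_0$. So by Proposition \ref{prop-family}, we have $\pm F_j>0$ on the face $\{a_j=\pm a_0\}$ for every $j\in J$. The Poincar\'e--Miranda theorem gives $\mathbf a\in\mathcal K$ with $\mathbf F(\mathbf a)=0$. We fix this parameter.

Let $k$ be the first index with $n_k>\frac12$. By Claim \ref{claim}, $b_i\ge2^ic_*d$ as long as $n_0,\dots,n_{i-1}\le\frac12$. Hence $k\le k_d$ and $\hat b_k=b_k$. We claim that
\begin{equation}\label{eq-exit}
b_k>\eps_1/2 .
\end{equation}
If not, then $|\mathbf p_k|>\eta_0b_k/2$. When $n_k\ge1$, the sum in the definition of $\mathbf F$ equals $\mathbf p_k\ne0$. When $n_k<1$, Claim \ref{claim} gives $n_{k+1}>1$. The sum then equals $(1-\chi_k)\mathbf p_k+\chi_k\mathbf p_{k+1}$, which has a positive inner product with $\mathbf p_k$. Both cases contradict $\mathbf F(\mathbf a)=0$, and \eqref{eq-exit} follows. Since $b_0\le C_0d$, we see from \eqref{eq-ind} and \eqref{eq-exit} that $k\to\infty$ as $d\to0$.

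\smallskip
\noindent{\bf Step 3.} We pass to the limit. Let $u^d:=(u^{d,\mathbf a})_{\theta^{k-1}}$. For $R=\theta^{-l}$ with $0\le l\le k-1$, \eqref{eq-ind} and \eqref{eq-exit} give
\begin{equation}\label{eq-final}
\cD(u^d_R)\le A_0\,p_1(u^d_R),\qquad\tfrac12\eps_1(\theta^\mu/2)^{l+1}\le p_1(u^d_R)\le\eps_1(2\theta^\mu)^l .
\end{equation}
As $C_0\theta\le A_0^{-1}$, Proposition \ref{prop-step}(c) applies to $u_R^d$. Using also $\cD\ge p_1/C_0$, we find that $|u^d|<\theta^{1-l}$ on the ball of radius
\[
R_l:=c\,\theta^{-l}\min_\pm\rho_\pm\big(c\,(\theta^\mu/2)^l\big)\le\theta^{-l},
\]
where $c$ is independent of $d$ and $l$. In particular, $u^d$ is a smooth solution of \eqref{eq-mse} on $B_{R_l}$. By the last condition in \eqref{eq-theta}, $R_l\to\infty$. The interior gradient estimate \cite{BDM} now shows that, along a sequence $d\to0$, the functions $u^d$ converge locally smoothly to an entire solution $u$ with $u(0)=0$.

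The inequalities \eqref{eq-final} pass to the limit, so they hold for $u$ and all $l\ge0$. Thus for $R=\theta^{-l}$, the numbers $\cD(u_R)$ and $p_1(u_R)$ are comparable and tend to zero. We apply Proposition \ref{prop-step}(a) with $\eta$ arbitrarily small, and get $p_1(u_{\theta R})/p_1(u_R)\to\theta^{-\mu}$. This proves (i) for $R=\theta^{-l}$, and \eqref{eq-crude} extends it to all $R$.

By (i) and \eqref{eq-thin}, the convergence in (ii) holds in $Q_1$. Applying this to $u_{LR}$ gives the convergence in $Q_L$ for every $L$.

Finally, by (i),
\[
R\rho_\pm(\cD(u_R))=R^{1-\frac\mu{1+\gamma_\pm}+o(1)}=R^{\frac1{\ell_\pm}+o(1)}.
\]
For $R=\theta^{-l}$, Proposition \ref{prop-step}(c) gives $\pm u<\theta R$ on the ball of radius $cR\rho_\pm(\cD(u_R))$. On the other hand, $\dist(0,S_\pm)=1$. So the definition of $\cD$ provides a point of norm $R\rho_\pm(\cD(u_R))$ at which $\pm u\ge R$. Since $\sup_{B_r}(\pm u)$ is nondecreasing in $r$, these two facts prove (iii).
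\end{proof}

\appendix

\section{Axially symmetric potentials}\label{sec-app}

We record some standard properties of the operator $L_\beta$ in \eqref{eq-Lbeta}. A half-disc means the part $\{r\ge0\}$ of a disc centered on the axis.

\begin{lemma}\label{lem-app}
Let $\beta>-1$.
\begin{enumerate}[(a)]
\item Regular solutions obey the maximum principle, with no condition on the axis. Each continuous function on the closed semicircle of a half-disc is the boundary value of a unique regular solution. The value of this solution at the center is its mean over any concentric semicircle with the weight $r^\beta$. On smaller half-discs, its derivatives are bounded in terms of its supremum. A regular solution on a connected domain which vanishes on an interval of the axis vanishes identically.
\item If $\beta\ge1$, every bounded solution is regular.
\item Let $\beta>1$, and let $V$ be continuous on $(0,1)\times(-1,1)$, with $L_\beta V\ge0$ where $V>0$. Suppose that $V\le r^{1-\beta}$, and that $r^{\beta-1}V\to0$ uniformly as $r\to0$. Then $V\le C(\beta)$ for $|t|\le\frac12$.
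\item Let $V$ be a regular solution which is continuous on $[0,1]\times[-L,L]$. If $V\ge-K$ everywhere and $V\ge a$ on $\{r=1\}$, where $a,K\ge0$, then
\[
V(0,0)\ge a-\frac{K+a}{(1+\beta)L^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the axis the equation reads $(1+\beta)V_{rr}+V_{tt}=0$. So the usual proof of the weak maximum principle applies. Let $G_l$ be the orthonormal polynomials for the weight $(1-\xi^2)^{(\beta-1)/2}$. The functions $s^lG_l(t/s)$ are solutions, and they are polynomials in $(r^2,t)$. Their linear combinations are dense among continuous functions on the unit semicircle. By the maximum principle, the Dirichlet problem is therefore solved by a series $\sum c_ls^lG_l(t/s)$ with bounded coefficients. The standard bounds for $G_l$ near $[-1,1]$ in the complex plane \cite{Szego} show that the sum is regular, and they give the derivative estimates. The mean value property follows from orthogonality. If $V=\sum_iV^{(i)}(t)r^{2i}$, then $(2i+2)(2i+1+\beta)V^{(i+1)}=-\p_t^2V^{(i)}$. This and analyticity give the last assertion.

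(b) On a half-disc, approximate the values of $V$ on the semicircle boundedly by continuous functions, changing them only near the two endpoints. By (a), the corresponding regular solutions subconverge to a regular solution $\tilde V$. We compare them with $V\pm\eta r^{1-\beta}$, or with $V\pm\eta\log(C/r)$ if $\beta=1$. Letting $\eta\to0$ at the end, we obtain $V=\tilde V$.

(c) Let $s_\pm$ be the distance to the point $(0,\pm1)$. Then $L_\beta s_\pm^{1-\beta}=(1-\beta)s_\pm^{-1-\beta}<0$. For $C=C(\beta)$ large and any $\eta>0$, the supersolution $C(s_+^{1-\beta}+s_-^{1-\beta})+\eta r^{1-\beta}$ exceeds $V$ near the whole boundary of the rectangle. It therefore bounds $V$, and we let $\eta\to0$.

(d) Compare $V$ with the regular solution $a-(K+a)L^{-2}\big(t^2+\frac{1-r^2}{1+\beta}\big)$.
\end{proof}

\end{document}
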